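\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\tt Step #1:}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{On the converse of the De Giorgi--Nash theorem and $L^p$ well-posedness for parabolic systems with rough coefficients}
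\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which algebraic assumptions on the coefficients make the Cauchy problem for the system $\partial_tu=\dv A\nabla u$ well-posed in $L^p$, when $A$ is measurable in space and time and has an arbitrary ellipticity ratio. Let $A$ take its values in the cone generated by a compact set of elliptic tensors. In each dimension $n\ge2$, the range of well-posedness is, up to its endpoints, the range in which the $p$-th power of some norm is a strict entropy for the cone. Existence fails above this range and uniqueness fails below it. For a complex equation, the $p$-ellipticity inequality, known to govern contractivity, is therefore necessary and sufficient for well-posedness. We also prove a converse of the De Giorgi--Nash theorem: in any dimension, solutions are always locally bounded if and only if the system is a triangular system of real scalar equations. An elliptic analogue holds for $n\ge3$. For the isotropic Lam\'e operator with a measurable modulus, the only admissible exponent is $p=2$, and stationary solutions can be unbounded. The main tools are high contrast limits of propagators, which are able to rearrange functions, and the Hahn--Banach theorem.
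\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the parabolic system
\begin{equation}\label{eq}
\partial_tu(t,x)=\dv\,(A(t,x)\nabla u(t,x)),\quad t>0,\ x\in\R^n,
\end{equation}
for $u$ with values in $\R^N$. A \emph{tensor} is a family $B=(B_{ij})_{1\le i,j\le n}$ of real $N\times N$ matrices. It acts on $\xi=(\xi_1,\dots,\xi_n)\in(\R^N)^n$ by $(B\xi)_i=\sum_jB_{ij}\xi_j$, and it is \emph{elliptic} if $\la B\xi,\xi\ra>0$ for $\xi\ne0$. A complex equation is a system with $N=2$. Given a non-empty compact set $\K$ of elliptic tensors, let $\A(\K)$ be the class of measurable coefficients
\begin{equation}\label{class}
A(t,x)=a(t,x)B(t,x),\qquad B(t,x)\in\K,\qquad 0<\inf a\le\sup a<\infty.
\end{equation}
The set $\K$, which may be a single tensor, prescribes the algebraic structure of the system. The real scalar $a$ expresses that, as in Nash's theorem, neither regularity nor a small ellipticity ratio is assumed. We address two questions.

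1) For which $\K$ and $p$ is the Cauchy problem well-posed in $L^p$ for all $A\in\A(\K)$?

2) For which $\K$ do the theorems of De Giorgi, Nash and Aronson hold for all $A\in\A(\K)$?

\begin{definition}\label{def:wp}
A global weak solution is a function $u\in L^2_{\rm loc}(0,\infty;H^1_{\rm loc})$ satisfying \eqref{eq} in the sense of distributions. For $1<p<\infty$, we say that \eqref{eq} is \emph{well-posed in $L^p$} if, for each $f\in L^p$, there is exactly one global weak solution $u\in L^\infty(L^p)$ such that $u(t)\to f$ in $L^p$ as $t\to0$.
\end{definition}

For a real scalar equation, solutions are H\"older continuous \cite{DG57,Na}, the propagators have Gaussian bounds \cite{Ar}, and all exponents are admissible. For systems, Auscher, Monniaux and Portal \cite{AMP} developed a theory that needs no maximum principle. It reduces well-posedness in $L^\infty(L^p)$ to uniform $L^p$ bounds for the propagators, and they obtain such bounds in a range $p<2$ under smallness or time regularity assumptions. Zato\'n \cite{Za} showed that the bounds always hold for $p$ close to $2$, and Hou \cite{Ho} treated rougher data. The admissible range depends on $A$ and is not identified in these works.

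Restrictions are necessary. This has been known for elliptic systems since \cite{DG68,Ma}. For complex parabolic equations, singular solutions were found by Frehse and Meinel \cite{FM} when $n\ge3$, by Mooney \cite{Mo} when $n\ge2$, with blow-up in any given $L^p$, $p>2$, and by Auscher, Egert and Kosmala \cite{AEK} when $n=1$. In these examples the coefficients are computed from a singular profile, so their structure cannot be prescribed. Positive results rest on smallness of the ellipticity ratio \cite{Ko}, or on testing the equation with a function of $u$. The second method leads to the $L^p$-dissipativity condition of Cialdea and Maz'ya \cite{CM} and to the $p$-ellipticity of Carbonaro and Dragi\v cevi\'c \cite{CD}; see \cite{DLP} for systems. The known converse statements concern estimates with constant one, that is, contractivity \cite{CM,CD} or the exact maximum principle \cite{KM}.

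We show that, for the classes $\A(\K)$, the second method already gives everything, provided that arbitrary norms on $\R^N$ are allowed.

\begin{definition}
An \emph{entropy} for $\K$ is a convex function $\Phi:\R^N\to\R$ such that
\begin{equation}\label{ent}
\la B\xi,D^2\Phi\,\xi\ra=\sum_{i,j}\la B_{ij}\xi_j,D^2\Phi\,\xi_i\ra\ge0\qquad\forall B\in\K,\ \forall\xi\in(\R^N)^n,
\end{equation}
as distributions on $\R^N$. For $1<p<\infty$, a \emph{$p$-entropy} is an entropy which is the $p$-th power of a norm. It is \emph{strict} if, away from the origin, it is $C^2$ and \eqref{ent} is strict for $\xi\ne0$.
\end{definition}

We call $\K$ \emph{irreducible} if no subspace of $\R^N$ other than $\{0\}$ and $\R^N$ is invariant under all the $B_{ij}$, $B\in\K$. We call it \emph{triangularisable} if all these matrices are upper triangular in one basis of $\R^N$.

\begin{theorem}\label{thm:main}
Let $n\ge2$. The exponents $p$ for which $\K$ has a strict $p$-entropy form an open interval $(p_-,p_+)$ containing $2$, and the following holds.
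\begin{enumerate}[{\rm(1)}]
\item If $p_-<p<p_+$, then \eqref{eq} is well-posed in $L^p$ for all $A\in\A(\K)$, and $\|u\|_{L^\infty(L^p)}\le C(\K,p)\|f\|_p$. If $\K$ is irreducible and $N\ge2$, then $1<p_-<p_+<\infty$ and the same is true for $p=p_\pm$.
\item If $p_+<p\le\infty$, there are $A\in\A(\K)$, $f\in C_c^\infty$ and $t_*>0$ such that the energy solution with datum $f$ satisfies $\limsup_{t\uparrow t_*}\|u(t)\|_{L^p(\{|x|<1\})}=\infty$.
\item If $1\le p<p_-$, there are $A\in\A(\K)$ and a non-zero global weak solution $u\in L^\infty(L^p)$ such that $\|u(t)\|_p\to0$ as $t\to0$.
\end{enumerate}
In {\rm(2)} and {\rm(3)}, the scalar $a$ takes two values and $B$ depends on $t$ only.
\end{theorem}

Thus existence fails in (2) (see Section~\ref{sec:prop}) and uniqueness fails in (3). For complex equations the criterion is explicit (Corollary~\ref{cor:complex}). For instance, when $n\ge2$ and $|\phi|<\pi/2$, the equation
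$$
\partial_tu=e^{i\phi}\dv\,(a(t,x)\nabla u)
$$
is well-posed in $L^p$ for all $a$ if and only if $|1-2/p|\le\cos\phi$. Time dependence is essential here, since Gaussian bounds hold when $a=a(x)$. The answer to the second question is as follows.

\begin{theorem}\label{thm:nash}
Let $n\ge1$. The following assertions are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $\K$ is triangularisable.
\item For all $A\in\A(\K)$, weak solutions are locally H\"older continuous and the propagators have Gaussian kernel bounds.
\item For all $A\in\A(\K)$, weak solutions are locally bounded.
\item For all $A\in\A(\K)$ and $1<p<\infty$, \eqref{eq} is well-posed in $L^p$.
\item For all $A\in\A(\K)$, the only global weak solution $u\in L^\infty(L^1)$ with $\|u(t)\|_1\to0$ as $t\to0$ is zero.
\end{enumerate}
\end{theorem}

That (i) implies the other assertions is classical in substance. The converse implications say that no other structure supports Nash's theorem. We prove the elliptic counterpart for $n\ge3$, where (i) must be understood up to multiplying the system by a constant matrix (Theorem~\ref{thm:ell}). The method also applies to the isotropic Lam\'e operator with a fixed Poisson ratio and a measurable modulus. There, (2) and (3) hold with $p_\pm=2$, and stationary solutions can be unbounded when $n\ge3$ (Theorems~\ref{thm:lame} and~\ref{thm:lame2}). The classical singular example in elasticity \cite{NS} is anisotropic. We do not settle the endpoints for reducible $\K$, nor the exact range of $p$ when $n=1$.

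Our approach is the following. With a large contrast in $a$, one can average a solution on any set while freezing it elsewhere. Repeated averaging exchanges the values on two sets, as in a countercurrent heat exchanger; a related fact on conditional expectations is used in \cite{CG}. Only the distribution of the values of $u$ then matters, and there is an alternative. Either one evolution concentrates a function by a definite factor, and repeating it at smaller scales creates a singularity with bounded contrast. Or all evolutions are uniformly bounded, and the Hahn--Banach theorem produces an entropy. This last step is modelled on axiomatic thermodynamics, namely the separation argument of \cite{FL} and the cancellation law of \cite{LY}. The trace arguments for matrix semigroups are classical \cite{RR}, and the realisation of networks by high contrast media is familiar in homogenisation \cite{CS}.

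Here is the plan. Section~\ref{sec2} collects facts on propagators and matrices. Section~\ref{sec3} studies entropies and proves the positive results. Section~\ref{sec4} describes high contrast limits, and Section~\ref{sec5} establishes the alternative above. In Section~\ref{sec6} we construct the singular solutions and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:nash} is proved in Section~\ref{sec7}, and Section~\ref{sec8} deals with stationary solutions.

\section{Preliminaries}\label{sec2}

\subsection{Notation}

We write $L^p=L^p(\R^n;\R^N)$, and $\la\cdot,\cdot\ra$ for the Euclidean and $L^2$ pairings. When eigenvalues are involved, spaces are complexified and pairings are extended bilinearly. The spectral radius of a matrix is $\rho(M)$. We set $\K^*=\{B^*:B\in\K\}$, where $(B^*)_{ij}=B_{ji}^T$; it is irreducible, or triangularisable, exactly when $\K$ is. We write $Z_rf(x)=f(rx)$, and $\eta_\eps$ for an even mollifier on $\R^N$ supported in $\{|z|<\eps\}$.

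We often use that a non-zero eigenvalue of a compact operator is stable: any operator close to it in norm has an eigenvalue nearby, and so does its adjoint.

\subsection{Propagators}\label{sec:prop}

For $f\in L^2$ and $s\ge0$, let $t\mapsto\Gamma(t,s)f$ be the energy solution of \eqref{eq} with datum $f$ at time $s$. It is continuous in $L^2$, and $\Gamma(t,s)$ is a contraction. We use three facts from \cite{AMP}, valid for systems as noted there.
\begin{enumerate}[(P1)]
\item If the $\Gamma(t,s)$ are uniformly bounded on $L^p$ and $f\in L^p$, then $\Gamma(t,0)f$ is a global weak solution (Proposition~4.8 and Lemma~4.10).
\item If $1\le p\le\infty$ and $u\in L^\infty(L^p)$ is a global weak solution, then $\la u(t),h\ra=\la u(s),\Gamma(t,s)^*h\ra$ for $0<s\le t$ and $h\in C_c$ (Theorem~5.1 and Proposition~4.3).
\item If $h\in C_c$ and $1\le q\le2$, then $\Gamma(t,s)^*h\to\Gamma(t,0)^*h$ in $L^q$ as $s\to0$ (proof of Proposition~5.11).
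\end{enumerate}
By (P2) and (P3), when $p\ge2$ and $f\in C_c^\infty$, the only possible solution in Definition~\ref{def:wp} is the energy solution.

\subsection{Semigroups of matrices}

\begin{lemma}\label{lem:trace}
Let $\M$ be an irreducible semigroup of real $N\times N$ matrices containing $I$, and let $\mathfrak A$ be its linear span. If $X\in\mathfrak A$ and $\tr(XM)=0$ for all $M\in\M$, then $X=0$. Consequently, $\M$ is bounded if $\rho\le1$ on $\M$.
\end{lemma}

\begin{proof}
Such matrices $X$ form an ideal of $\mathfrak A$. They are nilpotent because $\tr X^k=0$ for all $k\ge1$. If $Xz\ne0$, irreducibility gives $Y\in\mathfrak A$ with $YXz=z$, so that $YX$ is not nilpotent. Hence $X=0$. If $M_1,\dots,M_d\in\M$ span $\mathfrak A$, then $\max_k|\tr(XM_k)|$ is a norm on $\mathfrak A$. It is at most $N$ on $\M$ when $\rho\le1$.
\end{proof}

\begin{lemma}\label{lem:tri}
Let $\M$ be a semigroup of real $N\times N$ matrices which contains $\theta I$ for $0\le\theta\le1$ and is stable under $M\mapsto I-M$. If $\rho\le1$ on $\M$, then $\M$ is triangularisable over $\R$.
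\end{lemma}

\begin{proof}
The hypotheses pass to diagonal blocks, so we assume that $\M$ is irreducible and show that it consists of scalars. An eigenvalue $\zeta$ of $M\in\M$ satisfies $|\zeta|\le1$ and $|1-\zeta^k|\le1$ for all $k$, hence $\zeta\in[0,1]$. Let $\mathcal C$ be the closed convex cone generated by $\M$. It is stable under products. Its elements have non-negative eigenvalues, since for $c_k\ge0$,
$$
\sum_kc_kM_k=\lim_{\delta\downarrow0}\delta^{-1}\Big(I-\prod_k(I-\delta c_kM_k)\Big).
$$

Let $M\in\M$ have characteristic polynomial $\chi$, and let $f$ be a real polynomial which is non-negative on the spectrum of $M$. For $\delta>0$ and $L$ large, $f+\delta+L\chi^2$ is positive on $[0,1]$. By Bernstein's theorem it is a non-negative combination of polynomials $x^k(1-x)^l$. Hence $f(M)\in\mathcal C$.

If $M$ has a single eigenvalue $\zeta$, then $\pm(M-\zeta I)\in\mathcal C$. So $\tr((M-\zeta I)Y)=0$ for $Y\in\M$, and $M=\zeta I$ by Lemma~\ref{lem:trace}. Otherwise $\mathcal C$ contains $P$ and $I-P$ for a spectral projection $P\ne0,I$. For $X,Y\in\M$, the matrix $W=PX(I-P)+(I-P)YP\in\mathcal C$ has trace zero, so it is nilpotent. Thus $0=\tr W^2=2\tr(PX(I-P)Y)$. By Lemma~\ref{lem:trace}, $PX(I-P)=0$ for all $X\in\M$, which contradicts irreducibility.
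\end{proof}

\section{Entropies and well-posedness}\label{sec3}

In this section $n\ge1$, and $\lambda>0$ is such that $\la B\xi,\xi\ra\ge\lambda|\xi|^2$ for $B\in\K$.

\subsection{A sufficient condition}

Entropies form a convex cone containing $|z|^2$. It is stable under translations, the maps $\Phi\mapsto\Phi(s\,\cdot)$ for $s\in\R$, mollification, and locally uniform limits.

\begin{lemma}\label{lem:dual}
If $\Phi$ is a superlinear entropy for $\K$, its Legendre transform $\Phi^*$ is an entropy for $\K^*$. If $\Phi$ is a (strict) $p$-entropy, then $\Phi^*$ is a (strict) $p'$-entropy.
\end{lemma}

\begin{proof}
Where $\Phi$ is $C^2$ with an invertible Hessian $H$, the Hessian of $\Phi^*$ at the corresponding point is $H^{-1}$, and $\la B^*H\xi,H^{-1}H\xi\ra=\la B\xi,H\xi\ra$. This covers strict entropies, whose Hessian is invertible away from $0$. In general, apply it to $\Phi_k=\Phi*\eta_{1/k}+|z|^2/k\ge\Phi$, and note that $\Phi_k^*\to\Phi^*$ locally uniformly.
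\end{proof}

\begin{proposition}\label{prop:suff}
If $\K$ has a $p$-entropy $\Phi$, then \eqref{eq} is well-posed in $L^p$ for all $A\in\A(\K)$, and $\int\Phi(u(t))\le\int\Phi(f)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dual}, the Moreau envelopes $\Phi_k=(\Phi^*+|\cdot|^2/2k)^*$ are even entropies. They increase to $\Phi$ and satisfy $0\le D^2\Phi_k\le k$. Let $\Psi=\Phi_k*\eta_\eps-\Phi_k*\eta_\eps(0)$. For an energy solution,
$$
\frac{\rm d}{{\rm d}t}\int\Psi(u)=-\int\la A\nabla u,D^2\Psi(u)\nabla u\ra\le0.
$$
Letting $\eps\to0$ and then $k\to\infty$ gives $\int\Phi(\Gamma(t,s)f)\le\int\Phi(f)$ for $f\in L^2\cap L^p$. So the propagators are uniformly bounded on $L^p$, and (P1) provides a solution. For $f\in L^2\cap L^p$ we have $u(t)\to f$ in $L^2$. Fatou's lemma for $2^{p-1}(\Phi(u(t))+\Phi(f))-\Phi(u(t)-f)$ then gives convergence in $L^p$, and this extends to $f\in L^p$ by density. Uniqueness follows from (P2), since $\|\Gamma(t,s)^*h\|_{p'}\le C\|h\|_{p'}$.
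\end{proof}

\subsection{The critical exponents}

\begin{lemma}\label{lem:strict}
If $\K$ has a $q$-entropy and $2<p<q$, then $\K$ has a strict $p$-entropy.
\end{lemma}

\begin{proof}
Let $\Phi$ be a $q$-entropy. Let $0\le\chi\le1$ be smooth, radial, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. As $D^2(\chi\Phi^*)-\chi D^2\Phi^*$ is a bounded function, $\Xi=\chi\Phi^*+L|z|^2/2$ is an entropy for $\K^*$ when $L$ is large. Thus $\Theta=\Xi^*$ is an even entropy for $\K$. Since $\Xi\ge c|z|^{q'}$ and $\Xi(0)=0$, we have $0\le\Theta\le C|z|^q$. Moreover $\Theta=|z|^2/2L$ for $|z|>2L$.

For $0<\eps<1$, put $\vartheta=(1-\chi(\cdot/\eps))\,(\Theta*\eta_\eps)$. If $B\in\K\cup\{I\}$ and $|\xi|=1$, then
$$
\la B\xi,D^2\vartheta(z)\xi\ra\ge c\,\one_{|z|\ge2L+2}-C\eps^{q-2}\,\one_{\eps\le|z|\le2\eps},
$$
with $c,C>0$ independent of $\eps$. The function $\Psi(z)=\int_0^\infty\vartheta(sz)s^{-p-1}\,{\rm d}s$ is even, $p$-homogeneous, $C^2$, and positive away from $0$. For $|z|=1$ it satisfies $\la B\xi,D^2\Psi(z)\xi\ra\ge c'-C'\eps^{q-p}$, which is positive for small $\eps$. The case $B=I$ gives convexity.
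\end{proof}

If $\Phi$ is a strict $p$-entropy, then $\Phi^{q/p}$ is a strict $q$-entropy for $q$ near $p$, by compactness. With Lemmas~\ref{lem:dual} and~\ref{lem:strict}, this shows that the exponents of strict entropies form an open interval $(p_-(\K),p_+(\K))$ containing $2$, and that $p_-(\K)=p_+(\K^*)'$.

If $V$ is a subspace of $\R^N$ with orthogonal projection $P$, the \emph{compression} of $\K$ to $V$ consists of the tensors $(PB_{ij}|_V)$. They are elliptic.

\begin{lemma}\label{lem:block}
Let $p>2$ and let $V$ be invariant under all the $B_{ij}$. If the compressions of $\K$ to $V$ and $V^\perp$ have strict $p$-entropies $\Phi_1$ and $\Phi_2$, then $\K$ has one.
\end{lemma}

\begin{proof}
Split $z=(z^1,z^2)$ and $\xi=(\xi^1,\xi^2)$ accordingly, and let $B^0$ be the block diagonal part of $B$. Put $\Phi(z)=\Phi_1(z^1)+\Phi_2(z^2)+\delta|z|^p$. For $|z|=1$ the Hessian of $|z|^p$ is $p(I+(p-2)z\otimes z)$, so
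$$
\la B^0\xi,D^2\Phi(z)\xi\ra\ge\sum_{k=1,2}\big(c|z^k|^{p-2}+\delta p\lambda-C\delta|z^k|^2\big)|\xi^k|^2.
$$
For small $\delta$ the brackets are bounded below by a positive constant. If $J={\rm diag}(\eps I,I)$, then $JB_{ij}J^{-1}\to B^0_{ij}$ uniformly on $\K$ as $\eps\to0$. Hence $\Phi\circ J$ is a strict $p$-entropy for small $\eps$.
\end{proof}

\begin{proposition}\label{prop:ends}
We have $p_+(\K)=\infty$ if and only if $\K$ is triangularisable. If $\K$ is irreducible and $N\ge2$, then it has a $p_+$-entropy and a $p_-$-entropy.
\end{proposition}

\begin{proof}
When $N=1$, $|z|^p$ is a strict entropy for all $p$. So $p_+=\infty$ for triangularisable $\K$, by Lemma~\ref{lem:block}.

For $2<p<p_+$, let $\mathsf N_p^p$ be a strict $p$-entropy, normalised so that $\mathsf N_p\le|\cdot|$ with equality at a unit vector $\nu_p$. At that point $\nabla\mathsf N_p=\nu_p$ and $0\le D^2\mathsf N_p\le I$, so the Hessian of $\mathsf N_p^p$ is $p(p-1)\nu_p\otimes\nu_p+O(p)$. If $p_+=\infty$, we obtain in the limit a unit vector $\nu$ with $\sum_i\la\nu,(B\xi)_i\ra\la\nu,\xi_i\ra\ge0$ for all $B$ and $\xi$. Take $\xi=\nu\otimes e_i+s\,w\otimes e_j$ with $w\perp\nu$. The expression is affine in $s\in\R$, so its slope $\la\nu,B_{ij}w\ra$ vanishes. Thus $\nu^\perp$ is invariant. Strict entropies restrict to $\nu^\perp$, and $\K$ is triangularisable by induction on $N$.

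Now let $\K$ be irreducible and $N\ge2$, so that $p_+<\infty$. Along a sequence $p\uparrow p_+$, $\mathsf N_p$ converges to a seminorm $\mathsf N\ne0$, and $\Phi=\mathsf N^{p_+}$ is an entropy. Let $\mathsf N(w)=0$ and let $H$ be a value of $D^2(\Phi*\eta_\eps)$. Then $Hw=0$, so $\la B(\xi+s\,w\otimes e_j),H\xi\ra\ge0$ for all $s$ and $\xi$. This forces $HB_{ij}w=0$. Hence $\Phi$ is affine in the direction $B_{ij}w$, that is, $\mathsf N(B_{ij}w)=0$. The kernel of $\mathsf N$ is therefore invariant, and $\mathsf N$ is a norm. The case of $p_-$ follows by duality.
\end{proof}

Propositions~\ref{prop:suff} and~\ref{prop:ends} prove part (1) of Theorem~\ref{thm:main}.

\section{High contrast limits}\label{sec4}

In the constructions that follow, $\K$ is either as above, or consists of one \emph{Lam\'e tensor}
\begin{equation}\label{lame}
B\xi=\xi+\xi^T+\ell\,(\tr\xi)I,\qquad N=n\ge2,\quad\ell>-2/n.
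\end{equation}
In the first case, let $\Pi\xi=\xi$ and let $\RR$ be the space of constant functions. In the second, let $\Pi\xi$ be the symmetric part of $\xi$, and let $\RR$ be the space of fields $c+Wx$ with $W$ antisymmetric. In both cases
\begin{equation}\label{sect}
\la B\xi,\xi\ra\ge\lambda|\Pi\xi|^2,\qquad|\la B\xi,\xi'\ra|\le\Lambda|\Pi\xi|\,|\Pi\xi'|.
\end{equation}
A \emph{domain} is a bounded, connected, open Lipschitz set $U$. If $\pi_U$ is the orthogonal projection of $L^2(U)$ onto $\RR$, the inequalities of Poincar\'e and Korn give
\begin{equation}\label{korn}
\|u-\pi_Uu\|_{H^1(U)}\le C_U\|\Pi\nabla u\|_{L^2(U)}.
\end{equation}

\subsection{Flows}

Let $U$ be a domain, $B\in\K$, and let $L_U$ be the operator associated with the form $\int_U\la B\nabla u,\nabla v\ra$ on $H^1(U)$. The \emph{flow} on $U$ of duration $\tau$ is the contraction
$$
S_U(\tau)=e^{-\tau L_U}\oplus I\quad\text{on }L^2=L^2(U)\oplus L^2(U^c).
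$$
It fixes $\RR\one_U$, and so does its adjoint. By \eqref{korn} it converges in norm to $S_U(\infty)=\pi_U\oplus I$ as $\tau\to\infty$. As for any closed sectorial form \cite[Chapter~1]{Ou},
\begin{equation}\label{deriv}
\lim_{\tau\to0}\frac1\tau\int_U\la f-S_U(\tau)f,g\ra=\int_U\la B\nabla f,\nabla g\ra\qquad\forall f,g\in H^1(U).
\end{equation}
For $0<\eps<1$ and $0<\tau<\infty$, let $S_U^\eps(\tau)=e^{-\tau L^\eps}$, where $L^\eps=-\dv\,(\one_U+\eps\one_{U^c})B\nabla$ on $\R^n$. A product of such operators is a propagator for coefficients in $\A(\K)$.

\begin{lemma}\label{lem:conv}
As $\eps\to0$, $S_U^\eps(\tau)$ and its adjoint converge strongly to $S_U(\tau)$ and its adjoint. Moreover $\one_US_U^\eps(\tau)$ converges in norm to the compact operator $\one_US_U(\tau)$.
\end{lemma}

\begin{proof}
The functions $u_\eps=(I+L^\eps)^{-1}f$ are bounded in $H^1(U)\oplus L^2(U^c)$, and $\sqrt\eps\,\Pi\nabla u_\eps$ is bounded in $L^2$. Since $H^1(\R^n)$ is dense in the first space, $u_\eps$ converges weakly there to $u=(I+(L_U\oplus0))^{-1}f$. Next,
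$$
\|u_\eps\|_2^2+\int_U\la B\nabla u_\eps,\nabla u_\eps\ra\le\la f,u_\eps\ra\longrightarrow\la f,u\ra=\|u\|_2^2+\int_U\la B\nabla u,\nabla u\ra.
$$
Both terms on the left are weakly lower semicontinuous, so $u_\eps\to u$ in $L^2$. The Trotter--Kato theorem gives strong convergence of the semigroups, and the same applies to the adjoints.

By \eqref{sect}, the forms are sectorial uniformly in $\eps$, so $\|L^\eps e^{-\tau L^\eps}\|\le C/\tau$. Thus, if $\|f_\eps\|_2\le1$, the functions $(S_U^\eps(\tau)-S_U(\tau))f_\eps$ are bounded in $H^1(U)$. They tend to $0$ weakly by the convergence of the adjoints, hence strongly in $L^2(U)$.
\end{proof}

\subsection{Averages and exchanges}

Assume $n\ge2$ here and in Section~\ref{sec5}. Sets are bounded and measurable, with positive measure. Let $\mathcal G$ be the semigroup generated by the flows of finite duration, and let $\overline{\mathcal G}$ be its closure in the weak operator topology. It is a compact set of contractions, and a semigroup because multiplication is separately continuous. An operator is \emph{supported} in a set $\Sigma$ if it has the form $T'\oplus I$ on $L^2(\Sigma)\oplus L^2(\Sigma^c)$. Let $\T$ be the semigroup of the elements of $\overline{\mathcal G}$ that are supported in some set. It is invariant under conjugation by translations and dilations of $\R^n$.

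Let $\mathbb E_E$ be the operator that replaces a function on $E$ by its mean over $E$ and leaves it unchanged elsewhere.

\begin{lemma}\label{lem:av}
For every set $E$, we have $\mathbb E_E\in\T$.
\end{lemma}

\begin{proof}
There are domains $U_k$ with $|U_k\triangle E|\to0$ that contain the balls of volume $1/k$ centred at $ke_1,\dots,ke_n$. Indeed, approximate $E$ by finitely many balls and join all the balls by thin tubes, which is possible as $n\ge2$. Given $f\in L^2$, write $\pi_{U_k}f=c_k+W_kx$, where $W_k=0$ except in the Lam\'e case. These functions are bounded in $L^2(U_k)$. Integrating over $U_k\cap E$ shows that $c_k$ and $W_k$ are bounded, and integrating over the distant balls shows that $W_k\to0$. From $\int_{U_k}\pi_{U_k}f=\int_{U_k}f$ we get $c_k\to\fint_Ef$. Hence $S_{U_k}(\infty)f\to\mathbb E_Ef$ weakly.
\end{proof}

\begin{lemma}\label{lem:swap}
Let $E,F$ be disjoint sets with $|E|=|F|$. There is $X\in\T$, supported in $E\cup F$, such that $X(z\one_E)=z\one_F$ and $X(z\one_F)=z\one_E$ for all $z\in\R^N$.
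\end{lemma}

\begin{proof}
Cut $E$ and $F$ into $m$ pieces $E_i$ and $F_j$ of equal measure. Let $X_m$ apply the operators $\mathbb E_{E_i\cup F_j}$ in the lexicographic order of $(i,j)$. They act componentwise, so we may consider scalar functions. Start from $\one_E$, and let $c_{i,j}$ be the value on $E_i\cup F_j$ just after step $(i,j)$. Then
$$
c_{i,j}=\tfrac12(c_{i,j-1}+c_{i-1,j}),\qquad c_{i,0}=1,\quad c_{0,j}=0.
$$
So $c_{i,j}$ is the probability that a fair coin shows $j$ heads before $i$ tails. The final value on $F_j$ is $c_{m,j}$. For each $\delta>0$, it tends to $1$ uniformly for $j\le(1-\delta)m$, by the law of large numbers. Since $0\le X_m\one_E\le1$ and $\int X_m\one_E=|F|$, we get $X_m\one_E\to\one_F$ in $L^2$. Also $X_m\one_{E\cup F}=\one_{E\cup F}$. Take for $X$ a weak cluster point of $(X_m)$.
\end{proof}

We call $X$ the \emph{exchange} of $E$ and $F$.

\section{From uniform bounds to entropies}\label{sec5}

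\subsection{A renorming result}

\begin{proposition}\label{prop:renorm}
Let $1<p<\infty$. If the operators in $\T$ are uniformly bounded on $L^p$, then $\K$ has a $p$-entropy.
\end{proposition}

\begin{proof}
Let $C\ge1$ be such that $\|Tf\|_p^p\le C\|f\|_p^p$ for $T\in\T$.

\step{1} {\sl A preorder.} A simple function $f$ with bounded support has a \emph{law} $\sum_{z\ne0}|\{f=z\}|\,\delta_z$. Write $\mu\to\nu$ if $Tf=g$ for some $T\in\T$ and simple functions $f,g$ with laws $\mu,\nu$. Two functions with the same law are mapped to each other by elements of $\T$: exchange their level sets, passing through a distant copy. Hence the relation is transitive. If $\mu\to\nu$, then $c\mu\to c\nu$ for $c>0$, by dilation. Also $\mu+\sigma\to\nu+\sigma$ for every law $\sigma$, by placing a function with law $\sigma$ far away. It follows that $\mathcal N=\{\mu-\nu:\mu\to\nu\}$ is a convex cone in the space of finitely supported signed measures on $\R^N\setminus\{0\}$.

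\step{2} {\sl Separation.} On this space, define the sublinear functional
$$
Q(h)=C\int|z|^p\,{\rm d}h_+-\int|z|^p\,{\rm d}h_-.
$$
We claim that $Q\ge0$ on $\mathcal N$. If $h\in\mathcal N$, then $h_++\sigma\to h_-+\sigma$ for some law $\sigma$. Divide this relation by an integer $m$ and apply it $m$ times, reusing the same $\sigma/m$. We get $h_++\sigma/m\to h_-+\sigma/m$. The $L^p$ bound gives the claim as $m\to\infty$.

Thus $h\mapsto\inf_{k\in\mathcal N}Q(h+k)\ge-Q(-h)$ is finite and sublinear. By the Hahn--Banach theorem it dominates a linear functional $\varphi$. Then $\varphi\le Q$, and $\varphi\ge0$ on $\mathcal N$. Put $\Phi(z)=\varphi(\delta_z)$ and $\Phi(0)=0$. We obtain
\begin{equation}\label{mono}
|z|^p\le\Phi(z)\le C|z|^p,\qquad\int\Phi(Tf)\le\int\Phi(f),
\end{equation}
whenever $T\in\T$ and $f,Tf$ are simple with bounded support. Taking for $T$ an average shows that $\Phi$ is convex, hence continuous.

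\step{3} {\sl $\Phi$ is an entropy.} Let $S=S_U(\tau)$ be a flow on the unit cube, and $f\in L^\infty(U)$. Approximate $f$ uniformly by simple functions $f_k$, and average $Sf_k$ over the dyadic cubes of side $2^{-k}$. By \eqref{mono} and Fatou's lemma, $\int_U\Phi(Sf)\le\int_U\Phi(f)$. Since $S$ fixes constants and preserves means on $U$, the same holds with $\Phi$ replaced by $\Phi_\eps=\Phi*\eta_\eps$, and then by
$$
w\mapsto\delta^{-2}\big(\Phi_\eps(z+\delta w)-\Phi_\eps(z)-\delta\la\nabla\Phi_\eps(z),w\ra\big)\ge0.
$$
Let $H=D^2\Phi_\eps(z)\ge0$ and let $\delta\to0$. Fatou's lemma gives $\int_U\la HSf,Sf\ra\le\int_U\la Hf,f\ra$. By the Cauchy--Schwarz inequality, $\int_U\la f-Sf,Hf\ra\ge0$. For $f(x)=\sum_jx_j\xi_j$, \eqref{deriv} yields $\la B\xi,H\xi\ra\ge0$.

\step{4} {\sl Homogeneity.} The entropies lying between $|z|^p$ and $C|z|^p$ form a non-empty convex set, compact for locally uniform convergence. The commuting linear maps $\Phi\mapsto|s|^{-p}\Phi(s\,\cdot)$, $s\in\R\setminus\{0\}$, preserve it. By the Markov--Kakutani theorem they have a common fixed point, which is a $p$-entropy.
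\end{proof}

\subsection{Amplifiers}

For $T\in\T$ and sets $E,F$, define the matrix $M(T,E,F)$ by
$$
M(T,E,F)z=\fint_FT(z\one_E).
$$
For $2<q<\infty$, we call $(T,E,F)$ a \emph{$q$-amplifier} if $\rho(M(T,E,F))>(|E|/|F|)^{1/q}$. As $T$ is a contraction on $L^2$, the norm of this matrix is at most $(|E|/|F|)^{1/2}$. So an amplifier has $|F|<|E|$.

\begin{proposition}\label{prop:alt}
Let $\K$ be irreducible and $2<q<\infty$. If there is no $q$-amplifier, then $\K$ has a $p$-entropy for all $p\in(2,q)$.
\end{proposition}

\begin{proof}
Let $\M$ be the set of all matrices $(|F|/|E|)^{1/q}M(T,E,F)$. It contains $I$, and it is a semigroup. Indeed, given two triples, dilate the second so that $|E_2|=|F_1|$ and translate it far from the first. If $X$ exchanges $F_1$ and $E_2$, then
$$
M(T_2X\mathbb E_{F_1}T_1,E_1,F_2)=M(T_2,E_2,F_2)\,M(T_1,E_1,F_1).
$$

Let $V$ be invariant under $\M$, $z\in V$ and $w\in V^\perp$. Then $\la T(z\phi),w\psi\ra=0$ for all $T\in\T$ and scalar $\phi,\psi\in L^2$. Taking $f=x_jz$ and $g=x_iw$ in \eqref{deriv} gives $\la B_{ij}z,w\ra=0$. So $\M$ is irreducible.

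By assumption $\rho\le1$ on $\M$, hence $\M$ is bounded by Lemma~\ref{lem:trace}. This means that
$$
|\la T(z\one_E),w\one_F\ra|\le C|E|^{1/q}|F|^{1/q'}|z|\,|w|.
$$
The entries of $T$ are thus of restricted weak type $(q,q)$, uniformly for $T\in\T$. Interpolating with the $L^2$ bound \cite{SW}, we see that $\T$ is bounded on $L^p$ for $2<p<q$. Proposition~\ref{prop:renorm} concludes.
\end{proof}

\begin{corollary}\label{cor:amp}
If $\K$ is a compact set of elliptic tensors and $p_+(\K)<q<\infty$, there is a $q$-amplifier.
\end{corollary}

\begin{proof}
Choose an orthogonal decomposition of $\R^N$ in which $\K$ is block triangular with irreducible diagonal blocks. If no block had a $q$-amplifier, Proposition~\ref{prop:alt} and Lemmas~\ref{lem:strict} and~\ref{lem:block} would give $p_+(\K)\ge q$. So some block has one. As $M(T,E,F)$ is weakly continuous in $T$, we may assume that $T$ is a product of flows of this block. Form the same product with the corresponding tensors of $\K$. It is block triangular and has $T$ as a diagonal block, so it is a $q$-amplifier.
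\end{proof}

\section{Non-existence and non-uniqueness results}\label{sec6}

\subsection{Self-similar coefficients}

The next result, valid for $n\ge1$, turns one step of concentration into a singularity. The point is that one finite contrast works at all scales.

\begin{proposition}\label{prop:self}
Let $2<q<\infty$, $0<r<1$, and let $\Omega$ be an open ball containing $0$. Let $G_0$ be a product of flows on domains contained in $\Omega$, with durations in $(0,\infty]$. Assume that $\one_\Omega G_0$ has finite rank, and that $\one_\Omega Z_rG_0$ has an eigenvalue of modulus larger than $r^{-n/q}$. Then the conclusion of Theorem~\ref{thm:main}{\rm(2)} holds for $\K$ and all $p\ge q$, and that of Theorem~\ref{thm:main}{\rm(3)} holds for $\K^*$ and all $1\le p\le q'$.
\end{proposition}

\begin{proof}
{\tt Step 1:} {\sl Finite durations.} Replace the infinite durations by large ones, to get $G_1$ close to $G_0$ in norm. Put $G=S_\Omega(\tau)G_1$ with $\tau$ small. As $\one_\Omega G_0$ has finite rank, $\one_\Omega G$ is close to it in norm. So the compact operator $K=\one_\Omega Z_rG=\one_\Omega Z_r\one_\Omega G$ still has an eigenvalue of modulus larger than $r^{-n/q}$.

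\step{2} {\sl Finite contrast.} Let $G^\eps$ be obtained from $G$ by replacing each $S_U$ by $S_U^\eps$, and define $G_1^\eps$ likewise. By Lemma~\ref{lem:conv},
$$
X_\eps:=\one_\Omega(G^\eps-G)=\one_\Omega(S^\eps_\Omega-S_\Omega)G_1^\eps+\one_\Omega S_\Omega(G_1^\eps-G_1)\longrightarrow0
$$
in norm. For the last term, we use that $\one_\Omega S_\Omega$ is compact and that $(G_1^\eps)^*\to G_1^*$ strongly.

Let $\psi(x)=\eps^{-1/2}\dist(x,\Omega)$. Since $a=\eps$ outside $\Omega$, we have $a|\nabla\psi|^2\le1$. For an energy solution and a bounded Lipschitz function $\phi$, \eqref{sect} gives
$$
\frac{\rm d}{{\rm d}t}\|e^\phi u\|_2^2\le\frac{2\Lambda^2}\lambda\int a|\nabla\phi|^2e^{2\phi}|u|^2,
$$
and the same holds for the adjoint equation. By truncation, $e^{k\psi}(G^\eps)^*e^{-k\psi}$ is bounded on $L^2$ uniformly in $\eps$, for $k=1,2$. So is its adjoint, which we write $e^{-k\psi}G^\eps e^{k\psi}$. In particular $\|e^{2\psi}X_\eps^*\|\le C$, and by the Cauchy--Schwarz inequality $\|X_\eps e^\psi\|\le C\|X_\eps\|^{1/2}\to0$.

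Let $\tilde Z=e^{-\psi}Z_re^\psi$ and $\delta=\dist(r\Omega,\Omega^c)>0$. We have $\psi(rx)\le\psi(x)$ everywhere, and $\psi(rx)\le\psi(x)-\delta\eps^{-1/2}$ when $rx\notin\Omega$. So $\|\tilde Z\|\le r^{-n/2}$ and $\|\tilde Z\one_{\Omega^c}\|\to0$. Now write
$$
e^{-\psi}Z_rG^\eps e^\psi=\tilde Z\one_{\Omega^c}\,e^{-\psi}G^\eps e^\psi+\tilde ZX_\eps e^\psi+e^{-\psi}Z_r\one_\Omega G.
$$
The first two terms tend to $0$ in norm. The last tends to $K$ in norm, because $e^{-\psi}\to\one_\Omega$ strongly and $\one_\Omega G$ is compact. Fix $\eps$ small. The adjoint then has an eigenvector $e^\psi h$, so that
\begin{equation}\label{eig}
(G^\eps)^*Z_r^*h=\zeta h,\qquad|\zeta|>r^{-n/q},\qquad0\ne e^\psi h\in L^2.
\end{equation}

\step{3} {\sl Blow-up.} Let $A_0(t,x)$, $0<t<\tau_0$, be the coefficients whose propagator is $G^\eps$. Put $t_*=\tau_0/(1-r^2)$, $s_j=t_*(1-r^{2j})$, and
$$
A(t,x)=A_0\big(r^{-2j}(t-s_j),r^{-j}x\big)\quad\text{for }s_j<t<s_{j+1},\ j\ge0.
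$$
For $t\ge t_*$, let $A$ be a fixed element of $\K$. Then $A\in\A(\K)$ with $a\in\{\eps,1\}$, and $\Gamma(s_{j+1},s_j)=Z_r^{-j}G^\eps Z_r^j$. Choose a real $f\in C_c^\infty$ with $\la f,h\ra\ne0$. Its energy solution satisfies $Z_r^ju(s_j)=(Z_rG^\eps)^jf$. Pair this with $h$ and split the integral at $|x|=r^{-j}$:
$$
|\zeta|^j|\la f,h\ra|\le r^{-nj/q}\|u(s_j)\|_{L^q(\{|x|<1\})}\|h\|_{q'}+r^{-nj/2}\|f\|_2\|h\|_{L^2(\{|x|>r^{-j}\})}.
$$
By \eqref{eig}, $h\in L^{q'}$, the last term tends to $0$, and $\|u(s_j)\|_{L^q(\{|x|<1\})}\to\infty$.

\step{4} {\sl Non-uniqueness.} Consider the coefficients $A(t_*-t,x)^*$ for $0<t<t_*$, and let $t_j=r^{2j}t_*$. Their propagator from $t_{j+1}$ to $t_j$ is $(Z_r^*)^j(G^\eps)^*(Z_r^*)^{-j}$. By \eqref{eig}, the values $v(t_j)=\zeta^{-j}(Z_r^*)^jh$ define a weak solution $v$ on $(0,t_*]$.

For $t_{j+1}\le t\le t_j$ we have $v(t)=\zeta^{-j}(Z_r^*)^jg$ with $\|e^\psi g\|_2\le C$, by the weighted estimates of Step~2. Hence, for $1\le p\le q'$,
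$$
\|v(t)\|_p\le C\big(|\zeta|\,r^{n/p'}\big)^{-j}\longrightarrow0.
$$
For $t>t_*$, continue with a constant tensor of $\K^*$. The evolution is then a convolution with dilates of a Schwartz kernel, so $v\in L^\infty(L^p)$. Its real or its imaginary part is the required solution.
\end{proof}

\subsection{Main result}

\begin{proposition}\label{prop:link}
If $n\ge2$ and there is a $q$-amplifier, then the hypotheses of Proposition~\ref{prop:self} can be met.
\end{proposition}

\begin{proof}
Let $(T_0,E_0,F_0)$ be the amplifier, $M$ its matrix, and $r^n=|F_0|/|E_0|<1$. Put $E=\{|x|<1\}$ and $F=rE$. Dilate and translate the amplifier so that $|E_0|=|E|$ and it lies far from $E$. Let $X_1$ exchange $E$ and $E_0$, and let $X_2$ exchange $F_0$ and $F$. The operator $T=\mathbb E_FX_2\mathbb E_{F_0}T_0X_1$ produces functions that are constant on $F$, and $T(z\one_E)=Mz$ on $F$. So the map
$$
M_T:\RR\to\RR,\qquad w\mapsto Z_r\pi_FT(w\one_E),
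$$
has spectral radius $\rho(M)>r^{-n/q}$. By weak approximation, $\rho(M_G)>r^{-n/q}$ for some $G\in\mathcal G$.

Let $\Omega$ be a large ball centred at $0$ that contains $E$ and the domains used in $G$. Put $G_0=S_{\Omega\setminus\overline F}(\infty)S_F(\infty)G$. Then $\one_\Omega G_0$ has finite rank. The operator $\one_\Omega Z_rG_0$ has norm at most $r^{-n/2}$ and takes its values in $\RR\one_E\oplus\RR\one_{\Omega\setminus E}$. Write its restriction to this space as a $2\times2$ block matrix. The first diagonal block is $M_G$. The block from the first summand to the second tends to $0$ as $\Omega\uparrow\R^n$, because $G(w\one_E)$ has a fixed bounded support, while the elements of $\RR$ with unit norm in $L^2(\Omega\setminus F)$ tend to $0$ locally uniformly. So, for large $\Omega$, there is an eigenvalue of modulus larger than $r^{-n/q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
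Part (1) was proved in Section~\ref{sec3}. For (2), choose a finite $q\in(p_+,p]$ and combine Corollary~\ref{cor:amp} with Propositions~\ref{prop:link} and~\ref{prop:self}. For (3), do the same with $\K^*$ and a finite $q\in(p_+(\K^*),p']$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:complex}
Let $n\ge2$, $1<p<\infty$, and let $\K$ be a compact set of elliptic complex $n\times n$ matrices. The complex equation \eqref{eq} is well-posed in $L^p$ for all $A\in\A(\K)$ if and only if
\begin{equation}\label{pell}
{\rm Re}\sum_{i,j}B_{ij}\xi_j\Big(\overline{\xi_i}+\big(1-\tfrac2p\big)\xi_i\Big)\ge0\qquad\forall B\in\K,\ \forall\xi\in\mathbb C^n.
\end{equation}
\end{corollary}

\begin{proof}
The Hessian of $|z|^p$ at $z=1$ maps $w$ to $\frac{p^2}2(w+(1-\frac2p)\overline w)$. As the $B_{ij}$ commute with rotations, \eqref{pell} says that $|z|^p$ is an entropy. It is therefore sufficient, by Proposition~\ref{prop:suff}. It always holds if $\K$ is real. Otherwise $\K$ is irreducible. Well-posedness then forces $p\in[p_-,p_+]$, so there is a $p$-entropy by Proposition~\ref{prop:ends}. Its average over rotations is a multiple of $|z|^p$.
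\end{proof}

\begin{theorem}\label{thm:lame}
Let $\K$ consist of a Lam\'e tensor \eqref{lame}. Then parts {\rm(2)} and {\rm(3)} of Theorem~\ref{thm:main} hold with $p_-=p_+=2$.
\end{theorem}

\begin{proof}
For a unit vector $\nu$ we have $\sum\nu_i\nu_jB_{ij}=I+(1+\ell)\nu\otimes\nu$, and $1+\ell>0$. So $\K=\K^*$ is irreducible. Let $H$ be a value of the Hessian of a smooth entropy. Adding an antisymmetric matrix $W$ to $\xi$ does not change $B\xi$, so \eqref{ent} forces $\la B\xi,HW\ra=0$. As $B\xi$ ranges over all symmetric matrices, $H$ commutes with all of them and is scalar. Since $n\ge2$, a function whose Hessian is everywhere scalar is a quadratic polynomial. By mollification, there is no $p$-entropy for $p\ne2$. Proposition~\ref{prop:alt} thus gives a $q$-amplifier for every $q>2$, and Propositions~\ref{prop:link} and~\ref{prop:self} apply.
\end{proof}

\section{The converse of Nash's theorem}\label{sec7}

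\begin{proof}[Proof of Theorem~\ref{thm:nash}]
{\tt Step 1:} {\sl Triangular systems.} Assume (i). After an orthogonal change of the unknown, each component $u^k$ solves a real uniformly parabolic equation with source $\dv F^k$, where $|F^k|\le C\sum_{l>k}|\nabla u^l|$. Let $Q_s$ be backward parabolic cylinders with a common vertex, and $e_k(s)=\iint_{Q_s}|\nabla u^k|^2$. Compare $u^k$ on $Q_R$ with the solution of the homogeneous equation that has the same values on the parabolic boundary. Nash's theorem gives $\alpha>0$ such that
$$
e_k(s)\le C(s/R)^{n+2\alpha}e_k(R)+C\sum_{l>k}e_l(R),\qquad s\le R.
$$
By Campanato's iteration and descending induction on $k$, $\sum_ke_k(s)\le C(s/R)^{n+\alpha}\sum_ke_k(R)$. This yields scale invariant H\"older and $L^2$--$L^\infty$ estimates. They also hold for the adjoint system, and together they imply Gaussian bounds by \cite{HK}; see \cite[Proposition~4.13]{AMP}. So (ii) and (iii) hold. Assertion (v) follows from (ii) and (P2), and (iv) from Propositions~\ref{prop:suff} and~\ref{prop:ends}, the latter applied to $\K$ and $\K^*$.

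Now assume that (i) fails. It suffices to meet the hypotheses of Proposition~\ref{prop:self} for some $q$. Indeed, this contradicts (iii) and (iv), and the same result for $\K^*$ contradicts (v). For $n\ge2$ we have $p_+<\infty$, so Corollary~\ref{cor:amp} and Proposition~\ref{prop:link} apply. There remains the case $n=1$, where exchanges are not available.

\step{2} {\sl A semigroup in dimension one.} Let $\Omega=(-1,1)$, and let $[y|z]$ be the function equal to $y$ on $(-1,0)$ and to $z$ on $(0,1)$. For a product $G$ of flows on subintervals of $\Omega$, with durations in $(0,\infty]$, and an interval $F\subset\Omega$, define $M$ by $Mz=\fint_FG[0|z]$. Since $G$ fixes constants, $\fint_FG[y|z]=y+M(z-y)$. Let $\M$ be the closure of the set of these matrices. It is stable under $M\mapsto I-M$, by the reflection $x\mapsto-x$. Averaging on $(\theta-1,\theta)$ shows that $\theta I\in\M$ for $0\le\theta\le1$.

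Given $(G,F)$ and a small $\delta$, rescale $G$ to $(-\delta,\delta)$. Then average on $\delta F=(\alpha,\beta)$, on $(-1,\alpha)$ and on $(\beta,1)$. Call this product $G_\delta$. The function $G_\delta[y|z]$ equals
\begin{equation}\label{ins}
y+O(\delta)(|y|+|z|)\ \text{ on }(-1,\alpha),\qquad y+M(z-y)\ \text{ on }(\alpha,\beta),
\end{equation}
and is constant on each of these intervals. Apply next a rescaled copy of a second pair $(G',F')$, with matrix $M'$, in a small interval centred at $\alpha$. The resulting matrix is $M'M+O(\delta)$. Hence $\M$ is a semigroup.

\step{3} {\sl Conclusion.} Let $M(\tau)$ be the matrix given by $F=(0,1)$ and the flow $S_\Omega(\tau)$ of $B\in\K$. The function $w=\int_0^\infty(S_\Omega(\tau)[0|z]-z/2)\,{\rm d}\tau$ on $\Omega$ is odd and solves $-Bw''=\frac12{\rm sgn}(x)z$ with $w'(\pm1)=0$. Hence
$$
\int_0^\infty\big(M(\tau)-\tfrac12I\big)\,{\rm d}\tau=\tfrac16B^{-1}.
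$$
As $\K$ is not triangularisable, neither is $\M$. By Lemma~\ref{lem:tri}, some pair $(G,F)$ has $\rho(M)>1$.

Take $\delta$ small, $0<r<\beta-\alpha$, and $\varphi(x)=\alpha+rx$. By \eqref{ins}, the operator $f\mapsto\one_\Omega\,(G_\delta f)\circ\varphi$ preserves the space of functions $[y|z]$. On that space it is $O(\delta)$-close to $(y,z)\mapsto(y,y+M(z-y))$. So it has an eigenvalue of modulus larger than $1$, hence larger than $r^{-1/q}$ for some finite $q>2$. Also $\one_\Omega G_\delta$ has finite rank. After translating the fixed point of $\varphi$ to the origin, these are the hypotheses of Proposition~\ref{prop:self}.
\end{proof}

\section{Stationary solutions}\label{sec8}

In this section $n\ge3$; in lower dimensions stationary solutions are always continuous. A stationary system can be multiplied by a constant matrix, and this is the only change in the result.

\begin{theorem}\label{thm:ell}
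Let $\K$ be a compact set of elliptic tensors. The following assertions are equivalent.
\begin{enumerate}[{\rm(i)}]
\item There is an invertible matrix $P$ such that the matrices $PB_{ij}$, $B\in\K$, are upper triangular in one basis of $\R^N$.
\item For all time independent $A\in\A(\K)$, weak solutions of $\dv A\nabla u=0$ are locally bounded.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lame2}
For each Lam\'e tensor $B$, there is a positive measurable function $a$ on $\R^n$, with finitely many values, such that $\dv\,(aB\nabla u)=0$ has a solution in $H^1_{\rm loc}(\R^n)$ that is unbounded near $0$.
\end{theorem}

\subsection{Networks}

An \emph{element} consists of an open cube $U$, a tensor $cB$ with $c>0$ and $B\in\K$, and $m\ge2$ \emph{electrodes}. These are disjoint closed $(n-1)$-dimensional cubes in the open faces of $U$. For $v\in\RR^m$, let $u_v\in H^1(U)$ be equal to $v_k$ on the $k$-th electrode and satisfy $\int_U\la B\nabla u_v,\nabla\phi\ra=0$ for all $\phi\in H^1(U)$ vanishing on the electrodes. Set
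$$
Y(v,v')=c\int_U\la B\nabla u_v,\nabla u_{v'}\ra.
$$
Here $u_{v'}$ can be replaced by any function with the same electrode values. The form vanishes if all entries of $v$, or of $v'$, are equal, and $Y(v,v)>0$ otherwise.

A \emph{network} is a finite family of elements whose electrodes are grouped into \emph{nodes}, in such a way that the whole is connected. Each node carries a \emph{potential} in $\RR$, and the form $Y$ of the network is the sum of those of its elements. Two nodes $\mathsf0,\mathsf1$ are the \emph{inputs}. Their potentials determine all the others through Kirchhoff's law: $Y(v,v')=0$ for all $v'$ vanishing at the inputs. If $w$ is the potential at a node when the inputs have potentials $0$ and $z\in\R^N$, we call $M:z\mapsto w(0)$ a \emph{transfer matrix}.

\begin{proposition}\label{prop:net}
Consider a network whose closed cubes are disjoint and avoid $0$. If it has a transfer matrix with $\rho(M)>1$, there is a time independent $A\in\A(\K)$, with finitely many values, that has a stationary solution in $H^1_{\rm loc}(\R^n)$ unbounded near $0$.
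\end{proposition}

\begin{proof}
{\tt Step 1:} {\sl An infinite chain.} Call $\mathsf1'$ the node giving $M$. Add a node $\mathsf0'$, joined to $\mathsf0$ by one more element. Let $\mathcal F$ be the set of nodes other than the inputs, and $Jv=(v_{\mathsf0'},v_{\mathsf1'})$ for $v\in\RR^{\mathcal F}$. For small $r$, the dilates of the network by $r^j$, $j\in\mathbb Z$, are disjoint. Identify the nodes $\mathsf0',\mathsf1'$ of each copy with the inputs of the next smaller one. Give the nodes $\mathcal F$ of the $j$-th copy the potentials $\zeta^jZ_r^{-j}v$. Kirchhoff's law for the chain then reads $P_r(\zeta)v=0$, where
$$
\la P_r(\zeta)v,v'\ra=Y\big((\zeta^{-1}Z_rJv,v),(r^{n-2}\zeta Z_rJv',v')\big)
$$
and the first entries stand for the inputs. This is polynomial in $r$, with $Z_0w=w(0)$. The matrix $P_0(\zeta)$ is invertible for large $\zeta$. It is singular if $Mz=\zeta z$ with $\zeta\ne0$ and $z\ne0$: take for $v$ the response to the inputs $(0,z)$. By Hurwitz's theorem, we can fix $r$ small such that $\det P_r$ has an isolated zero $\zeta_1$ with $1<|\zeta_1|<r^{1-n/2}$.

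\step{2} {\sl Wires.} For each $\alpha\in\mathcal F$, choose a domain $W_\alpha$ away from $0$ that touches the cubes of the chain exactly along the electrodes of the node $\alpha$. Take thin neighbourhoods of polygonal trees in general position, ending in prisms over the electrodes. As $n\ge3$, we can make all the sets $r^j\overline{W_\alpha}$ disjoint. We can also arrange that the cubes and the wires $r^jW_\alpha$, glued along the electrodes, form a locally Lipschitz open subset $\mathcal C$ of $\R^n\setminus\{0\}$. Let $O$ be its exterior and fix $B_0\in\K$. Let $A_\eps$ equal $\eps^{-1}B_0$ on the wires, $\eps B_0$ on $O$, and the given tensors on the cubes.

Let $H_\zeta$ be the space of $u\in H^1_{\rm loc}(\R^n\setminus\{0\})$ with $Z_ru=\zeta u$, with the norm of $H^1(\{r<|x|<1\})$. Write $\zeta=r^s$ and $u=|x|^s\tilde u$. Then $\dv A_\eps\nabla$ on $H_\zeta$ becomes a holomorphic family of Fredholm operators of index $0$ on the compact manifold $(\R^n\setminus\{0\})/r^{\mathbb Z}$. The same holds for the Dirichlet problem for $\dv B_0\nabla$ in $O$. The latter is injective for $s=1-n/2$, as one sees by testing with $\overline u$. Hence it is invertible off a discrete set. Choose a small circle $\gamma$ around $\zeta_1$ that avoids this set and the zeros of $\det P_r$.

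\step{3} {\sl Convergence on $\gamma$.} Let $g\in\RR^{\mathcal F}$. Identify it with the functional $v'\mapsto\sum_\alpha\int_{W_\alpha}\la g_\alpha,v'_\alpha\ra$, and also with the function supported in the wires that equals $g_\alpha$ on $W_\alpha$ and satisfies $Z_rg=\zeta r^{-2}g$. Let $\zeta\in\gamma$ and let $u\in H_\zeta$ solve $-\dv A_\eps\nabla u=g$. Put $v_\alpha=\pi_{W_\alpha}u$ and $\kappa=\|u\|_{H_\zeta}+|g|$. We use three kinds of test functions on $\mathcal C$, extended boundedly with compact support.

First, test with an extension of $\overline{u-v_\alpha}$ from $W_\alpha$ that vanishes on the other wires. By \eqref{korn}, $\|u-v_\alpha\|_{H^1(W_\alpha)}\le C\eps\kappa$. Second, test with functions on a cube $U$ that vanish on its electrodes. Together with the first bound, this shows that $u$ is $C\eps\kappa$-close in $H^1(U)$ to the solution of that element with the potentials of Step~1. Third, test with a function equal to $v'_\alpha$ on each $W_\alpha$ and to $0$ on the other wires. This gives
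$$
|P_r(\zeta)v-g|\le C\eps\kappa.
$$
By the choice of $\gamma$, the norm of $u$ on $O$ is controlled by its norm on $\mathcal C$. So $\kappa\le C(|v|+|g|+\eps\kappa)\le C(|g|+\eps\kappa)$. Therefore $v\to P_r(\zeta)^{-1}g$ as $\eps\to0$, uniformly on $\gamma$.

\step{4} {\sl Conclusion.} Suppose that $\dv A_\eps\nabla$ were injective on $H_\zeta$ for all $\eps$ and all $\zeta$ in the closed disc bounded by $\gamma$. Then $u$ would exist and $v$ would be holomorphic in this disc. By Step~3 and the maximum modulus principle, $P_r^{-1}$ would have no pole at $\zeta_1$, which is false. So, for some $\eps$ and some $\zeta$ with $1<|\zeta|<r^{1-n/2}$, there is a non-zero solution $u\in H_\zeta$. It is $H^1$ near $0$ because $|\zeta|^2r^{n-2}<1$, and it solves the equation across $0$ because a point has zero capacity. As $|\zeta|>1$, its real or its imaginary part is unbounded.
\end{proof}

\subsection{Proofs of the elliptic results}

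\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Assume (i). The matrix $P\sum\nu_i\nu_jB_{ij}$ is invertible for unit vectors $\nu$ and $B$ in the convex hull of $\K$. By connectedness and compactness, each of its diagonal entries has a fixed sign and stays away from $0$. So Step~1 of the proof of Theorem~\ref{thm:nash} applies to $\dv PA\nabla u=0$ and gives (ii).

Assume (ii). Potentials are now constants, so the position of the cubes is irrelevant. Let $\M$ be the closure of the set of transfer matrices. By Proposition~\ref{prop:net}, $\rho\le1$ on $\M$. Exchanging the inputs replaces $M$ by $I-M$. Fix an element with two electrodes; its form is $\la Y_0(v_1-v_2),v_1'-v_2'\ra$ with $Y_0$ invertible. Two multiples of it in series give $\theta I$. Given two networks, attach the inputs of the second to the node $\mathsf0$ and to another node of the first, and multiply its tensors by $\delta$. As $\delta\to0$, the transfer matrices multiply. So Lemma~\ref{lem:tri} applies, and $\M$ is upper triangular in some basis.

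Consider an element with form $\sum\la Y_{kl}v_l,v_k'\ra$, and let $k\ne l$. Multiply its tensor by $\delta$. Attach its $l$-th electrode to $\mathsf1$, its $k$-th to a new node joined to $\mathsf0$ through $Y_0$, and the others to $\mathsf0$. The transfer matrix at the new node is $-\delta(Y_0+\delta Y_{kk})^{-1}Y_{kl}$. Dividing by $\delta$ and letting $\delta\to0$, we see that $Y_0^{-1}Y_{kl}$ is upper triangular. This also holds for $k=l$, since $\sum_lY_{kl}=0$. To obtain (i) with $P=Y_0^{-1}$, it remains to show that each $B_{ij}$ is a limit of linear combinations of such matrices $Y_{kl}$.

Let $U=(0,1)^n$. Cut $[0,1]$ into $m$ equal intervals. Let $g_m$ be $2$-Lipschitz, constant on the middle half of each interval, with $|g_m(t)-t|\le1/m$. Take as electrodes the products of these middle halves in each face of $U$. The functions
$$
\phi^m_j(x)=x_j+\big(1-m\dist(x,\partial U)\big)_+\big(g_m(x_j)-x_j\big)
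$$
are constant on each electrode and converge to $x_j$ in $H^1(U)$. Let $u_m$ be the solution of the element with the electrode values of $z\phi_j^m$. This sequence is bounded in $H^1(U)$. The indicator functions of the electrodes converge weakly to $2^{1-n}$ on $\partial U$, so any weak limit of $u_m$ has the trace of $zx_j$. As it solves the equation, it equals $zx_j$. Hence $\int_U\la B\nabla u_m,\nabla(w\phi_i^m)\ra\to\la B_{ij}z,w\ra$ for all $z,w\in\R^N$. The left-hand side is a linear combination of the $\la Y_{kl}z,w\ra$ with coefficients independent of $z$ and $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lame2}]
We build a lever. Fix an element with two electrodes. Shrink it by a factor $h$, translate it by $y$, and multiply its tensor by $h^{2-n}$. For a difference of potentials $w\in\RR$, its energy $Y_{y,h}(w)$ is comparable to $|w(y)|^2+h^2|\nabla w|^2$.

Let $e$ be a unit vector. Join a node to $\mathsf1$ by such an element at $e$, and to $\mathsf0$ by one at $2e$. Since $B$ is symmetric, its potential $w_h$ minimises $Y_{e,h}(w-z)+Y_{2e,h}(w)$. So the transfer matrices, given by $M_hz=w_h(0)=2w_h(e)-w_h(2e)$, are bounded as $h\to0$. If $z\perp e$, the field $w(x)=2z+\la z,x\ra e-\la e,x\ra z$ belongs to $\RR$ and has energy $O(h^2)$. Hence $w_h(e)\to z$, $w_h(2e)\to0$ and $M_hz\to2z$. Thus $\rho(M_h)>1$ for small $h$, and Proposition~\ref{prop:net} applies.
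\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Ar} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1968), 607--694.
\bibitem{AEK} P. Auscher, M. Egert, and B. W. Kosmala, \emph{Singular solutions to parabolic equations in one space dimension}, arXiv:2609.17351.
\bibitem{AMP} P. Auscher, S. Monniaux, and P. Portal, \emph{On existence and uniqueness for non-autonomous parabolic Cauchy problems with rough coefficients}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{19} (2019), 387--471.
\bibitem{CS} M. Camar-Eddine and P. Seppecher, \emph{Determination of the closure of the set of elasticity functionals}, Arch. Ration. Mech. Anal. \textbf{170} (2003), 211--245.
\bibitem{CD} A. Carbonaro and O. Dragi\v cevi\'c, \emph{Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients}, J. Eur. Math. Soc. \textbf{22} (2020), 3175--3221.
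\bibitem{CG} A. S. Cherny and P. G. Grigoriev, \emph{Dilatation monotone risk measures are law invariant}, Finance Stoch. \textbf{11} (2007), 291--298.
\bibitem{CM} A. Cialdea and V. Maz'ya, \emph{Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients}, J. Math. Pures Appl. \textbf{84} (2005), 1067--1100.
\bibitem{DG57} E. De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino \textbf{3} (1957), 25--43.
\bibitem{DG68} E. De Giorgi, \emph{Un esempio di estremali discontinue per un problema variazionale di tipo ellittico}, Boll. Un. Mat. Ital. \textbf{1} (1968), 135--137.
\bibitem{DLP} M. Dindo\v s, J. Li, and J. Pipher, \emph{The $p$-ellipticity condition for second order elliptic systems and applications to the Lam\'e and homogenization problems}, J. Differential Equations \textbf{302} (2021), 367--405.
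\bibitem{FL} M. Feinberg and R. Lavine, \emph{Thermodynamics based on the Hahn--Banach theorem: the Clausius inequality}, Arch. Rational Mech. Anal. \textbf{82} (1983), 203--293.
\bibitem{FM} J. Frehse and J. Meinel, \emph{An irregular complex-valued solution to a scalar linear parabolic equation}, Int. Math. Res. Not. (2008).
\bibitem{HK} S. Hofmann and S. Kim, \emph{Gaussian estimates for fundamental solutions to certain parabolic systems}, Publ. Mat. \textbf{48} (2004), 481--496.
\bibitem{Ho} H. Hou, \emph{On well-posedness for non-autonomous parabolic Cauchy problems with rough initial data}, arXiv:2505.09387.
\bibitem{Ko} A. Koshelev, \emph{Regularity problem for quasilinear elliptic and parabolic systems}, Lecture Notes in Math. 1614, Springer, 1995.
\bibitem{KM} G. Kresin and V. Maz'ya, \emph{Maximum principles and sharp constants for solutions of elliptic and parabolic systems}, Amer. Math. Soc., 2012.
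\bibitem{LY} E. H. Lieb and J. Yngvason, \emph{The physics and mathematics of the second law of thermodynamics}, Phys. Rep. \textbf{310} (1999), 1--96.
\bibitem{Ma} V. Maz'ya, \emph{Examples of nonregular solutions of quasilinear elliptic equations with analytic coefficients}, Funct. Anal. Appl. \textbf{2} (1968), 230--234.
\bibitem{Mo} C. Mooney, \emph{Singularities of complex-valued solutions to linear parabolic equations}, arXiv:1805.02419.
\bibitem{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.
\bibitem{NS} J. Ne\v cas and M. \v St\'{\i}pl, \emph{A paradox in the theory of linear elasticity}, Apl. Mat. \textbf{21} (1976), 431--433.
\bibitem{Ou} E. M. Ouhabaz, \emph{Analysis of heat equations on domains}, Princeton Univ. Press, 2005.
\bibitem{RR} H. Radjavi and P. Rosenthal, \emph{Simultaneous triangularization}, Springer, 2000.
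\bibitem{SW} E. M. Stein and G. Weiss, \emph{An extension of a theorem of Marcinkiewicz and some of its applications}, J. Math. Mech. \textbf{8} (1959), 263--284.
\bibitem{Za} W. Zato\'n, \emph{Tent space well-posedness for parabolic Cauchy problems with rough coefficients}, J. Differential Equations \textbf{269} (2020), 11086--11164.
\end{thebibliography}
}
\end{document}
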